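\documentclass[reqno,10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dv}{\operatorname{div}}

\title[Bose Gas at Zero Scattering Length]{Ground State Energy of Dilute Bose Gas at Zero Scattering Length and the Onset of the Quantum Liquid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When attraction is added to a repulsive pair potential, the energy per particle of a dilute Bose gas can equal $4\pi a\rho$ at most until the scattering length $a$ reaches zero. We determine what happens at that point and beyond it, assuming that a weak additional three-body attraction would not bind the particles. At $a=0$ the energy per particle in the thermodynamic limit is $D\rho^2/6$, where $D>0$ is the three-body scattering hypervolume of the pair potential. For small $a<0$ the particles form a self-bound liquid of density $12\pi|a|/D$ and binding energy $24\pi^2a^2/D$ per particle, and the smallest bound cluster has of order $a^{-2}$ particles. We verify the assumption for a class of smooth, spherically symmetric pair potentials.
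\end{abstract}

\maketitle

\section{Introduction}

For a repulsive pair potential with scattering length $a$, a dilute Bose gas has energy $4\pi a\rho$ per particle to leading order. This goes back to Dyson \cite{D} and to Lieb and Yngvason \cite{LY}, and the next term is now known as well \cite{FS,BBCOS}. Potentials with an attractive part are harder. Lee \cite{L} obtained the lower bound for $V_1-\lambda V_2$ with $\lambda$ small, and Yin \cite{Y} for shallow or narrow wells. See \cite{So} for a survey.

These results stop before the attraction changes the state of the system. Seiringer \cite{Se} showed that bound states must exist once $a<0$. Physicists expect that, for potentials such as that of Lennard-Jones, the gas survives exactly until $a=0$ and then turns into a dilute liquid \cite{MNP,Z,M}. The liquid should be stabilized by three-body collisions \cite{Bu}, whose strength is the hypervolume introduced by Tan \cite{T}. In this paper we prove this picture at the level of the energy and the local density.

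We consider $N$ bosons in three dimensions with the Hamiltonian
\begin{equation}
H_N(V)=-\sum_{j=1}^N\Delta_j+\sum_{i<j}V(x_i-x_j).
\end{equation}
All potentials are bounded, spherically symmetric and compactly supported. The scattering length is defined by the radial solution of $(-2\Delta+V)f=0$ that equals $1-a/|x|$ for large $|x|$.

\begin{defn}[The ground state energy]
Let $E(N,S,V)$ be the infimum of the spectrum of $H_N(V)$ in $S\subset\R^3$ with Dirichlet boundary conditions. We set $E_N(V)=E(N,\R^3,V)$, and say that $N$ particles bind if $E_N(V)<0$. The energy per particle $e(\rho,V)$ is the limit of $E(N,[0,L]^3,V)/N$ as $N,L\to\infty$ with $N/L^3\to\rho$.
\end{defn}

Our estimates apply to both the upper and the lower limit. Let $\nu_i(r)$ be the number of $j\ne i$ with $|x_j-x_i|\le r$, and put
\begin{equation}
\cT_r=\sum_i(\nu_i(r)-1)_+ .
\end{equation}
This vanishes unless three particles are close together.

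\begin{defn}[Critical potential]\label{critical}
A potential $V$ supported in $|x|\le R$ is critical if

a) the equation $(-2\Delta+V)f=0$ has a positive radial solution with $f=1$ for $|x|\ge R$, so that $a=0$;

b) there is $\delta>0$ such that $H_N(V)\ge\delta\,\cT_{6R}$ on $\R^{3N}$ for all $N$.
\end{defn}

Condition b) says that there is no binding, and that a sufficiently weak three-body attraction does not produce any. We will see that it then holds with any radius in place of $6R$.

\begin{defn}[Three-body hypervolume]\label{hyper}
Use the coordinates $y=(x_2-x_1,x_3-x_1)$ for translation invariant functions of three particles. Then
\begin{equation}
D=\inf\int_{\R^6}\Psi\,H_3(V)\Psi\,dy ,
\end{equation}
where $\Psi\in H^2_{\rm loc}(\R^6)$ is real and equals $\prod_{i<j}f(x_i-x_j)$ outside a compact set.
\end{defn}

To measure the local density, divide $\R^3$ into cubes of side $\ell$, and let $\varrho_i$ be the number of particles in the cube of $x_i$, divided by $\ell^3$. A bar denotes the average over all translations of this grid. The main theorem is the following.

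\begin{thm}\label{main}
Let $V$ be critical. Then $0<D<\infty$. Let $U\ge0$ be a potential with $\int U>0$. For small $\lambda\ge0$ let $a\le 0$ be the scattering length of $V_\lambda=V-\lambda U$, and set
\[
\varepsilon(\varrho)=4\pi a\varrho+\frac D6\varrho^2,\qquad
\rho_0=\frac{12\pi|a|}{D},\qquad \mu_0=-\varepsilon(\rho_0)=\frac{24\pi^2a^2}{D}.
\]

(i) As $\rho\to0$ and $\lambda\to0$, in any relation to each other,
\begin{equation}
e(\rho,V_\lambda)=\varepsilon\big(\max\{\rho,\rho_0\}\big)+o\big((\rho+\lambda)^2\big).
\end{equation}
In particular, $e(\rho,V)=\frac D6\rho^2(1+o(1))$.

(ii) As $\lambda\downarrow0$, we have $\inf_NE_N(V_\lambda)/N=-\mu_0(1+o(1))$. For every $\eta>0$ there is $\bar n$ such that, for small $\lambda>0$, $\ell=(\bar n/\lambda)^{1/3}$ and all $N$,
\begin{equation}\label{saturation}
H_N(V_\lambda)\ge-(1+\eta)\mu_0N+\mu_0\sum_i\overline{\min\{(\varrho_i/\rho_0-1)^2,1\}} .
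\end{equation}

(iii) There are $c,C>0$ such that, for small $\lambda>0$, $N$ particles do not bind if $N\le c\,a^{-2}$, and they bind if $N\ge Ca^{-2}$.
\end{thm}

Inequality \eqref{saturation} describes a liquid. In any state of nearly minimal energy per particle, almost all particles see the density $\rho_0$, although there is no container. The second theorem shows that critical potentials exist.

\begin{thm}\label{examples}
Let $\chi\ge0$ be a non-zero, smooth, radial function supported in $|x|\le1/2$, and let $m=\epsilon\,\chi*\chi$. If $\epsilon>0$ is small enough, then
\begin{equation}
V=-\frac{2\Delta m}{1-m}
\end{equation}
is critical.
\end{thm}

\begin{rem}
Write a critical potential as $V_+-V_-$. By Theorem \ref{main} with $U=V_-$, the potential $V_+-tV_-$ binds some number of particles if and only if $t>1$. This is the exact end of the gas phase in such a family, whereas \cite{L} concerns small $t$. Some condition like b) is needed, since three particles can bind even when $a>0$ \cite{Ba}.
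\end{rem}

\begin{rem}
The closest rigorous result that we know is that of Nam, Ricaud and Triay \cite{NRT}. They find an energy per particle of order $\rho^2$ for a non-negative three-body potential and no pair potential. Triay and Visconti \cite{TV} study the stability of a scaled pair attraction in the presence of a three-body repulsion. Here there is no three-body potential. The repulsion is generated by the pair potential, after its two-body energy has cancelled exactly. The formulas for $\rho_0$ and $\mu_0$ and the order $a^{-2}$ in (iii) are the ones predicted in the physics literature, see \cite{Z}.
\end{rem}

\begin{rem}
We do not prove condensation. We show that $e$ is constant for $\rho\le\rho_0$ only up to the error in (i), and we do not verify b) for the Lennard-Jones potential.
\end{rem}

The letters $c,C$ denote positive constants that never depend on $N$.

\section{Outline of the Proof}

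\emph{Step 1: Non-negativity for weak potentials. (Theorem \ref{examples}.)}

We complete the square in the kinetic energy with a vector field obtained by inverting an $N\times N$ matrix. The remainder vanishes for isolated pairs. It is positive on average in sparse regions, and a second vector field makes it positive in dense regions. This step is independent of the others.

\medskip
\emph{Step 2: Removal of the two-body energy. (Lemma \ref{cubes}.)}

We factor out $f$ for each isolated pair. What remains is a non-negative kinetic form and a potential supported on triples. Condition b) bounds both by the energy.

\medskip
\emph{Step 3: Upper bound. (Lemma \ref{upper}.)}

We add a three-body factor to the trial state. Together with Step 2, this gives $D>0$.

\medskip
\emph{Step 4: Clusters of four or more particles. (Lemmas \ref{hardy} and \ref{thinning}.)}

This is the main difficulty. Condition b) holds only in the whole space, and localizing it at the interparticle distance would cost $\rho^{2/3}$ per particle, much more than $\rho^2$. Instead we delete at random the particles that are far from clusters, and apply b) to the rest. A many-body Hardy inequality bounds the cost. The deletion is a configuration dependent form of geometric localization \cite{Le}. Close pairs were separated from larger clusters, by a different method, in \cite{Y}.

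\medskip
\emph{Step 5: Lower bound. (Lemmas \ref{dyson} and \ref{boxes}, Theorem \ref{main}.)}

For isolated triples we use a three-body version of Dyson's lemma, in the spirit of \cite{NRT}. We conclude with the cell method of \cite{LY}, averaging over the position of the grid as in \cite{CLY,L}.

\section{Nonnegativity of Ground State Energy}

This section proves Theorem \ref{examples}. Its notation is local to the section, and $o(1)$ refers to $\epsilon\to0$, uniformly in $N$ and in the configuration. Condition a) holds with $f=1-m$ and $R=1$. For a real vector field $A=(A_j)$ with $A_j$ Lipschitz in $x_j$, integration by parts gives
\begin{equation}\label{square}
\langle\Psi,H_N\Psi\rangle=\sum_j\|(\nabla_j+A_j)\Psi\|^2+\langle\Psi,E[A]\Psi\rangle,\qquad
E[A]=\sum_{i<j}V(x_i-x_j)+\dv A-|A|^2 .
\end{equation}

Write $\chi_j=\chi(x_j-y)$ and $u_y=\sum_j\nabla\chi_j$. Let $M_{jk}=m(x_j-x_k)$ for $j\ne k$ and $M_{jj}=0$, and define
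\[
L_{jk}=-\Delta m(x_j-x_k)=\epsilon\int\nabla\chi_j\cdot\nabla\chi_k\,dy,\qquad
F_{jk}=\nabla m(x_j-x_k),\qquad F_j=\sum_kF_{jk}=-\epsilon\int\chi_ju_y\,dy .
\]
The matrices $L$ and $\mathbf m=M+m(0)$ are positive semidefinite. Hence $Z=(1+M)^{-1}$ satisfies $0\le Z\le2$.

Let $N_y$ be the number of particles within distance $100$ of $y$, and let $\gamma_y=\epsilon N_y/(1+\epsilon N_y)$. We will prove $H_N\ge c\Sigma$, where
\[
\Sigma=\epsilon^2\int1(N_y\ge3)\,N_y^2\gamma_y\,dy\ \ge\ c\,\epsilon^3\cT_6 .
\]
Fix a threshold $n_0\in[\epsilon^{-1/40},\epsilon^{-1/20}]$. Let $\cD=\{y:N_y>n_0\}$, and let $\cD_+$ be its $10$-neighbourhood. Fix a smooth $\theta\ge0$ supported in the unit ball with $\int\theta=1$, and put
\[
\sigma=\theta*1_{\cD^c},\qquad \cS=\epsilon^2\int_{\cD}\gamma_y|u_y|^2dy,\qquad \cB=\epsilon^3n_0^3|\cD_+| .
\]
Since $N_y>n_0$ on $\cD$, we have $\epsilon^3\int_\cD N_y^2\,dy=o(1)\Sigma$.

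\begin{lem}\label{field1}
Let $A=ZF$. There are bounded functions $k_3,k_4$ of three and four variables, independent of $\epsilon$ and supported where each variable has length at most $5$, with $\int k_3>0$ and $\int k_4=0$, for which the following holds. Let $X_z$ be $\epsilon^3$ times the sum of $k_3$ and $k_4$ over tuples of distinct particles, with positions measured from $z$. Then, for each $\eta>0$,
\[
E[A]\ge\int_{\cD^c}X_z\,dz+c\epsilon\sum_{j:\,\nu_j(1)\ge2}(1-\sigma(x_j))\frac{w_j^2}{1+w_j}-(\eta+o(1))\Sigma-C_\eta(\cS+\cB),
\]
where $w_j=\sum_kM_{jk}$.
\end{lem}

\begin{proof}
Put $S=MZM$, so that $Z=1-M+S$. We have $\nabla_j\cdot F_k=L_{jk}$ for $j\ne k$ and $\nabla_k\cdot F_k=-\sum_{j\ne k}L_{jk}$. Differentiating the inverse matrix gives
\[
\dv A=\sum_{j\ne k}(Z_{jk}-Z_{kk})L_{jk}-\sum_{j,k}Z_{jj}F_{jk}\cdot A_k-\sum_{j,k}Z_{jk}F_{jk}\cdot A_j .
\]
The potential energy is $\sum_{j\neq k}L_{jk}/(1-M_{jk})$, and $F\cdot A-|A|^2=A\cdot MA$. Therefore
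\begin{align}\label{EA}
E[A]={}&{\rm Tr}(MLM\,Z)+\sum_{j\ne k}\frac{L_{jk}M_{jk}^2}{1-M_{jk}}-\sum_{j,k}S_{jj}L_{jk}+A\cdot\mathbf mA\\
&-m(0)|A|^2-\sum_{j,k}Z_{jk}F_{jk}\cdot A_j-\sum_{j,k}S_{jj}F_{jk}\cdot A_k .\nonumber
\end{align}

Join two particles if their distance is at most $1$. The function $E[A]$ is additive over connected components. It vanishes on components of one or two particles, because there $A=-\nabla\log f$. We discard these components from all sums, but leave $N_y$ and $\cD$ unchanged. The number of remaining particles is at most $C\epsilon^{-3}\Sigma$.

\emph{General bounds.} Since $M$ has non-negative entries, $M\le{\rm diag}(w_j)$. Thus the trace in \eqref{EA} is at least $\sum_j(MLM)_{jj}/(1+w_j)$. Poincar\'e's inequality for the compactly supported function $y\mapsto\sum_kM_{jk}\chi_k$ gives
\begin{equation}\label{mainterm}
(MLM)_{jj}=\epsilon\int\Big|\sum_kM_{jk}\nabla\chi_k\Big|^2dy\ge c\epsilon w_j^2 .
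\end{equation}
Next, $S\le2M^2$, $S_{jj}=Z_{jj}-1\le2m(0)$ and $(Z-1)^2\le2S$. Hence, whenever $|y-x_j|\le1$,
\begin{equation}\label{Sbound}
S_{jj}+\sum_{k\ne j}Z_{jk}^2\le C\epsilon\gamma_y .
\end{equation}
Note also that $A\cdot\mathbf mA=\epsilon\int|\sum_j\chi_jA_j|^2dy$. By \eqref{Sbound} and the Schwarz inequality in $y$, the last term of \eqref{EA} is at least $-\sqrt\epsilon\,A\cdot\mathbf mA-C\sqrt\epsilon\,\Sigma$.

For $I\subset\R^3$ let $F^I_j=-\epsilon\int_I\chi_ju_y\,dy$. We claim that
\begin{equation}\label{Abound}
\epsilon|ZF^I|^2\le2\epsilon\,F^I\cdot ZF^I\le C\epsilon^2\int_I\gamma_y|u_y|^2dy\le C\Sigma .
\end{equation}
For the part of $I$ where $\epsilon N_y\le1$, use $|F^I|^2\le C\epsilon^2\int_IN_y|u_y|^2$. For the other part, use $|v\cdot F^I|^2\le(v\cdot\mathbf mv)\,\epsilon\int_I|u_y|^2$ for all $v$, together with $\mathbf m\le1+M$.

We are left with six terms. Regard $(1-\sqrt\epsilon)A\cdot\mathbf mA$ as an integral over $y$, and the other five as sums over $j$. Split each using the weights $\sigma$ and $1-\sigma$, evaluated at $y$ or at $x_j$.

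\emph{Weight $1-\sigma$.} Keep the first term, using \eqref{mainterm}, and drop $A\cdot\mathbf mA\geq0$. Only particles within distance $1$ of $\cD$ contribute. Let $\cS_+\le\cS+C\cB$ be defined as $\cS$, with $\cD_+$ in place of $\cD$.

The second term of \eqref{EA} is bounded by $C\epsilon^3\int_{\cD_+}N_y^2\le o(1)\Sigma+C\cB$. The third is bounded by $C(\cS_+\Sigma)^{1/2}$, by \eqref{Sbound} and $\sum_kL_{jk}=\epsilon\int\nabla\chi_j\cdot u_y\,dy$.

Write $F=F^{\cD_+}+F'$. On the particles considered here, $F'$ vanishes and so $ZF'=-ZMF'$. Moreover $|MF'|\le C\epsilon n_0|F'|$ and $\epsilon|F'|^2\le C\Sigma$. By \eqref{Abound}, the sum of $\epsilon|A_j|^2$ over these particles is at most $C\cS_++o(1)\Sigma$. This bounds the fifth term. It also bounds the sixth by $C(\cS_++o(1)\Sigma)^{1/2}\Sigma^{1/2}$, since $\sum_j|\sum_kZ_{jk}F_{jk}|^2\le C\epsilon\Sigma$ by \eqref{Sbound}.

\emph{Weight $\sigma$.} Where $\sigma>0$, there are at most $n_0$ particles within distance $99$. There
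\[
|S_{jj}-(M^2)_{jj}|\le C\epsilon^3n_0^2,\qquad |Z_{jk}+M_{jk}|\le C\epsilon^2n_0\quad(k\neq j).
\]
Also, $A-F=-MA$ has norm at most $C\epsilon n_0|A|$ on such particles. We may thus replace each term by its part of order $\epsilon^3$, with a total error $C\sqrt\epsilon\,n_0^4\Sigma=o(1)\Sigma$. The result is $\int_{\cD^c}\widetilde X_zdz$, where $\widetilde X_z$ is the same third order expression with the weight $\theta(\cdot-z)$.

The function $\widetilde X_z$ is a sum of $p$-body terms with $p\le4$, and a direct expansion gives
\[
\int\widetilde X_zdz=\sum_{i,j,k}\Big[L_{ij}(M_{ik}M_{kj}-M_{ik}^2)+M_{ij}(F_{ij}+F_{ik})\cdot F_{jk}\Big]+\sum_{i,j,k,l}M_{ij}F_{ik}\cdot F_{jl},
\]
with distinct indices. So the one- and two-body terms of $\widetilde X_z$ integrate to zero in $z$. Their integral over $\cD^c$ is therefore bounded by $C\epsilon^3\int_\cD N_z^2=o(1)\Sigma$. The other terms define $X_z$, to which the discarded components do not contribute. Integrating the displayed kernels over relative coordinates, we find
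\[
\int k_4=0,\qquad \int k_3=2\int|p|^2\hat\chi(p)^6\frac{dp}{(2\pi)^3}>0.\qedhere
\]
\end{proof}

\begin{lem}\label{field2}
There is a vector field $A'$ such that
\[
\epsilon E[A']\ge\epsilon\int_{\cD^c}X'_z\,dz+c\,\cS-o(1)\Sigma-C\cB,\qquad
X'_z=-\sum_j\theta(x_j-z)\sum_{k\ne l}F_{jk}\cdot F_{jl}.
\]
\end{lem}

\begin{proof}
Let $C_0=\|\chi\|_1\|\chi\|_\infty$ and $\alpha_y=(1+(1+2C_0)\epsilon N_y)^{-1}$. Define $A'_j=-\epsilon\int\chi_jv_{jy}\,dy$, where
\[
v_{jy}=\sum_k\frac{\nabla\chi_k}{1-M_{jk}}\quad(y\notin\cD),\qquad v_{jy}=\alpha_yu_y\quad(y\in\cD).
\]
The number $N_y$ does not change while $x_j$ moves in the support of $\chi_j$. So $A'_j$ is smooth in $x_j$, and $N_y$ is never differentiated.

Write the potential energy plus $\dv A'$ as an integral over $y$. Add to the integrand $\epsilon\sum_j\dv(\chi\nabla\chi)(x_j-y)$, whose integral is zero. The integrand becomes
\[
\epsilon(1-\alpha_y)|u_y|^2+O(\epsilon^2N_y^2)\ \text{ on }\cD,\qquad
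-\epsilon\sum_{j\ne k}\frac{\chi_j\nabla\chi_k\cdot F_{jk}}{(1-M_{jk})^2}\ \text{ on }\cD^c .
\]
The second expression is $O(\epsilon^2N_y^2)$, and its integral over all $y$ is $\sum_{j\ne k}|F_{jk}|^2/(1-M_{jk})^2$.

If $x_j$ is at distance more than $1$ from $\cD$, then $A_j'=\sum_kF_{jk}/(1-M_{jk})$. The diagonal terms in $|A_j'|^2$ then cancel the terms just found. For the other particles, the Schwarz inequality bounds the sum of $|A'_j|^2$ by
\[
C_0\epsilon^2\int_\cD\alpha_y^2N_y|u_y|^2dy+C\cB/\epsilon\le\frac\epsilon2\int_\cD(1-\alpha_y)|u_y|^2dy+C\cB/\epsilon .
\]
Inserting the weight $\sigma(x_j)$ in the off-diagonal terms for these particles costs another $C\cB/\epsilon$. Finally, multiply by $\epsilon$ and replace the remaining denominators by $1$, at a cost $o(1)\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Average \eqref{square} for $A$ and $A'$ with weights $1-s$ and $s=K\epsilon$. Given $\eta$, choose $K$ so large that the terms containing $\cS$ have a non-negative sum.

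The square containing $A$ is still available. For each $z$ with $3\le N_z\le n_0$, we take from it $\epsilon^2(\frac12|\nabla_j\Psi|^2-|A_j\Psi|^2)$ for every particle within distance $100$ of $z$. This is allowed because $\epsilon$ is small. The terms $|A_j|^2$ cost $C\epsilon\Sigma$, by \eqref{Abound}.

Now fix which $n=N_z$ particles lie in this ball, and fix the positions of the others. We obtain a Neumann problem with gap $c\epsilon^2$, perturbed by $(1-s)X_z+sX'_z$. The perturbation is bounded by $C\epsilon^3n^4$. Its mean is at least $c\epsilon^3n^3$, since $\int k_4=0$ and $\int\nabla m=0$. We use \cite[Lemma 3.2]{L}: if the constant function is the ground state, the gap is $g$ and $\|X\|_\infty\le g/4$, then the perturbed ground state energy is at least the mean of $X$ minus $2\|X\|_\infty^2/g$. Here this gives $c\epsilon^3n^3-C\epsilon^4n^8\ge c'\epsilon^3n^3$. For $N_z\le2$ the perturbation vanishes.

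The positive terms obtained so far are
\[
c\epsilon^3\int1(3\le N_z\le n_0)N_z^3\,dz+c\epsilon\sum_{j:\,\nu_j(1)\ge2}(1-\sigma(x_j))\frac{w_j^2}{1+w_j}\ \ge\ c_1\Sigma ,
\]
with $c_1$ independent of $\eta$ and $K$. To see the inequality, suppose $N_z>n_0$. Then a nearby cube of a fixed grid contains at least $cN_z$ particles, and the grid can be chosen so fine that $m\ge c\epsilon$ for two particles in one cube. If $\sigma\le1/2$ at all these particles, the sum accounts for $\epsilon^2N_z^2\gamma_z$. Otherwise a set of centres near the cube, of measure at least $c$, lies in $\cD^c$, and the integral accounts for it.

Taking $\eta=c_1/2$, we have proved $H_N\ge(c_1/2-o(1))\Sigma-C\cB$. Finally, average over $n_0$ with respect to the normalized measure $dn_0/n_0$. A point lies in $\cD_+$ only if $n_0$ is smaller than the number of particles within distance $110$ of it. So the average of $\cB$ is at most $C\Sigma/|\log\epsilon|$. This proves $H_N\ge c\Sigma$.
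\end{proof}

\section{Removal of the Two-Body Energy}

From now on $V$ is any critical potential, and we choose units with $R=1/6$. Write $\nu_i=\nu_i(1)$, $\tau_i=(\nu_i-1)_+$ and $\omega=\log f\in W^{2,\infty}$.

Choose a smooth $\beta\ge0$ that equals $1$ for $|x|\le2R$ and vanishes for $|x|\ge3R$. Choose a smooth $\vartheta$ with $\vartheta(0)=1$ that vanishes on $[1/2,\infty)$. For a configuration $X=(x_1,\dots,x_N)$ define
\begin{equation}\label{Omega}
\Omega(X)=\sum_{i<j}\omega(x_i-x_j)\,\vartheta\Big(\sum_{k\ne i,j}\beta\big(x_k-\tfrac{x_i+x_j}2\big)\Big),\qquad
W_i=\frac12\sum_{j\neq i}V(x_i-x_j)-\Delta_i\Omega-|\nabla_i\Omega|^2 .
\end{equation}
The pairs that contribute to $\Omega$ are disjoint, and their midpoints are at least $3R/2$ apart. Using also $|\nabla\beta|^2\le C\beta$, we obtain the following properties.
\begin{enumerate}
\item[($\Omega$1)] Removing particle $i$ changes $\Omega$ by at most $C$, and does not change it if $\nu_i=0$.
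\item[($\Omega$2)] $\nabla_i\Omega$ and $W_i$ depend only on the particles within distance $1$ of $x_i$, and $|\nabla_i\Omega|^2\le C\nu_i$.
\item[($\Omega$3)] If $\nu_i\le1$, then $\nabla_i\Omega=\sum_j\nabla\omega(x_i-x_j)$ and $W_i=0$. In general $|W_i|\le C\tau_i$.
\end{enumerate}

It suffices to consider normalized, non-negative, compactly supported Lipschitz functions $\Psi$. Let $\E$ be the expectation with respect to $\Psi^2dX$, and set
\[
\Phi=e^{-\Omega}\Psi,\qquad \xi_i=\nabla_i\log\Phi,\qquad q_i=|\xi_i|^2 .
\]
Integration by parts and condition b) give
\begin{equation}\label{gauge}
\cE:=\langle\Psi,H_N(V)\Psi\rangle=\E\sum_i(q_i+W_i),\qquad \E\sum_i(q_i+\tau_i)\le C\cE .
\end{equation}
In the same way, $D$ is the infimum of
\begin{equation}\label{E3}
\cE_3(F)=\int_{\R^6}\sum_{i=1}^3\big(|\nabla_iF|^2+W_iF^2\big)e^{2\Omega}dy
\end{equation}
over $F\in H^1_{\rm loc}$ equal to $1$ outside a compact set. We may restrict to smooth, positive, symmetric $F$, since averaging $F^2$ over permutations does not increase $\cE_3$.

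Let $B\subset\R^3$ be a cube or a ball of size $s\ge1$. Let $B_r$ be the set of points of $B$ within distance $r$ of a given point of $B$, and let $\phi_B$ be the mean of $\phi$. The Sobolev--Poincar\'e inequality implies
\begin{gather}
\int_{B_r}|\phi-\phi_B|^2\le Cr^2\int_B|\nabla\phi|^2,\label{P1}\\
s^{-3}\int_B\phi^2\le C\int_B|\nabla\phi|^2+C\int_{B_1}\phi^2,\label{P2}\\
\int_{B_1}\phi^2\le C\int_B|\nabla\phi|^2+Cs^{-3}\int_B\phi^2.\label{P3}
\end{gather}
We apply these to $\Phi$ as a function of one particle, with the others fixed. By ($\Omega$1), the weight $e^{2\Omega}$ only changes the constants. Put $h(t)=\min\{t,t^2\}$.

\begin{lem}\label{cubes}
Let $B$ be a cube of side $s\ge2$. Condition on a given set of $n\ge3$ particles being exactly the ones in $B$. Then
\begin{equation}\label{cube}
n\,h(n/s^3)+s^{-3}\,\E\sum_{x_i\in B}\nu_i\le C\,\E\sum_{x_i\in B}(q_i+\tau_i).
\end{equation}
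Consequently, for all $r\ge1$,
\begin{equation}\label{count}
\E\sum_i1(\nu_i(r)\ge2)\,h\big(\nu_i(r)/r^3\big)\le C\cE .
\end{equation}
\end{lem}

\begin{proof}
Divide $B$ into $k^3$ equal cubes, where $k=\lfloor(\min\{n,s^3\}/3)^{1/3}\rfloor$, and condition on the cube containing each particle. We can form at least $(n-2k^3)/3\ge n/9$ disjoint triples, each inside one small cube. For such a triple $i,j,l$, apply \eqref{P2} in $x_j$ and then in $x_l$, both times around $x_i$. This gives $(k/s)^6\le C\E(q_j+q_l+\tau_i)$. It proves the bound on the first term when $n\le Cs^3$. For larger $n$, counting particles in cubes of diameter at most $1$ gives $\sum\tau_i\ge cn^2/s^3$.

For the second term, note that $\nu_i\le\tau_i+1(\nu_i\ge1)$. Let $I_{il}$ indicate that a particle other than $i$ and $l$ is within distance $1$ of $x_i$. Then $1(\nu_i\ge1)\le(n-2)^{-1}\sum_{l\neq i}I_{il}$, where $l$ runs over the particles in $B$. Applying \eqref{P2} in $x_l$ gives
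\[
\E I_{il}\le Cs^3\,\E\big[q_l+I_{il}1(|x_l-x_i|\le1)\big].
\]
The last product sums over $l$ to at most $2\tau_i$, and \eqref{cube} follows.

To get \eqref{count}, sum over a grid of side $20r$, average over its translations, and use \eqref{gauge}.
\end{proof}

In particular, $\E\cT_r\le C_r\cE$ for every $r$. We may therefore enlarge $R$ and assume that $U$ is also supported in $|x|\le R$. First order perturbation of the scattering equation gives
\begin{equation}\label{kappa}
8\pi a=-\lambda\kappa+O(\lambda^2),\qquad\kappa=\int Uf^2>0 .
\end{equation}

\section{Upper Bound of Ground State Energy}

\begin{lem}\label{upper}
Let $D'>D$ be a real number. Let $u\ge0$ be smooth and supported in the open unit cube, with $\int u^2=1$. Put $\rho=N/L^3$. Then, as $\rho\to0$ and $N\to\infty$, uniformly in $0\le\lambda\le1$,
\[
\frac{E(N,[0,L]^3,V_\lambda)}N\le\frac{D'}6\rho^2\int u^6-\frac{\lambda\kappa}2\rho\int u^4+\frac C{L^2}+o(\rho^2+\lambda\rho).
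\]
\end{lem}

\begin{proof}
Choose a smooth, positive, symmetric $F$ with $\cE_3(F)<D'$. Let
\[
\Omega'=\Omega+\sum_{i<j<k}\log F(x_i,x_j,x_k)\;\vartheta\Big(\sum_{l\ne i,j,k}\beta\Big(\frac{x_l-(x_i+x_j+x_k)/3}{r_0}\Big)\Big).
\]
Here $r_0$ is so large that the contributing triples are disjoint and well separated. Then $\Omega'$ satisfies ($\Omega$1) and ($\Omega$2), with some radius $r_1$ in place of $1$. Take $\Psi$ proportional to $e^{\Omega'}\prod_iu_L(x_i)$, where $u_L=L^{-3/2}u(\cdot/L)$.

Let $J$ be a set of at most four particles, and fix all the others. By ($\Omega$1), the conditional density of the particles in $J$ is
\begin{equation}\label{conditional}
(1+O(\rho))\,e^{2\Omega'(X)-2\Omega'(X_{J^c})}\prod_{i\in J}u_L(x_i)^2 .
\end{equation}
Indeed, the exponential is bounded, and it equals $1$ outside a set of probability $O(\rho)$ for the product measure.

For any $\eta>0$ we have $q_i\le(1+\eta)|\nabla_i(\Omega'-\Omega)|^2+C_\eta|\nabla\log u_L(x_i)|^2$. The last term has expectation at most $C/L^2$. The first term and $W_i$ are bounded by $C\nu_i(r_1)$, and vanish unless $\nu_i(r_1)\ge2$.

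By \eqref{conditional}, groups of four or more nearby particles contribute $O(\rho^3N)$. Isolated triples contribute
\[
\binom N3\big(\cE_3(F)+O(\eta)+o(1)\big)\int u_L^6 .
\]
Similarly, $\E\sum_{i<j}U(x_i-x_j)=\binom N2(\kappa+o(1))\int u_L^4$. Take $\eta$ small.
\end{proof}

Apply \eqref{cube} on a grid with $s^3=4/\rho$. In the thermodynamic limit at least half of the particles lie in cubes containing three or more. Hence $e(\rho,V)\ge c\rho^2$ for small $\rho$. Comparison with Lemma \ref{upper} shows that $D>0$. It is clear that $D<\infty$.

\section{Lower Bound of Ground State Energy}

We first need a measure of how close a particle is to being in a cluster. Fix lengths $1\le b\le b_1$ and a number $0<\sigma\le1$. For a set $\alpha$ of four particles with centre of mass $c_\alpha$, put
\[
d_\alpha^2=b^2+\sum_{i\in\alpha}|x_i-c_\alpha|^2,\qquad g_\alpha=g(d_\alpha),\qquad
g(d)=\Big(\frac bd\Big)^{13/2}\Big(1+\frac{d^2}{b_1^2}\Big)^{-10}.
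\]
Define
\[
G_i=\sum_{\alpha\ni i}g_\alpha,\qquad \Lambda_i=\frac1{\sigma+G_i}\sum_{\alpha\ni i}\frac{g_\alpha}{d_\alpha^2}.
\]
Moving one particle by at most $10b$ changes every $d_\alpha$, $g_\alpha$ and $G_i$ by at most an absolute factor. In particular, $G_i$ and $G_j$ are comparable if $|x_i-x_j|\le10b$, because they agree when $x_i=x_j$.

\begin{lem}\label{hardy}
There is a constant $C$, depending only on $V$, such that
\[
\E\sum_i\Lambda_i\le C\cE
\]
whenever $b\ge C$ and $b_1$ is large enough in terms of $b$ and $\sigma$.
\end{lem}

\begin{proof}
Let $\cG=\sum_i\log(\sigma+G_i)$ and $\Lambda=\sum_i\Lambda_i$. Define
\[
\Gamma_j=\sum_{\alpha\ni j}\sum_{i\in\alpha}\frac{g_\alpha}{d_\alpha^2(\sigma+G_i)},\qquad\text{so that}\quad\sum_j\Gamma_j=4\Lambda .
\]
For $d\in\{b,2b,4b,\dots\}$, let $s_{jd}$ be the sum of $g_\alpha/(\sigma+G_i)$ over $i\in\alpha\ni j$ with $d\le d_\alpha<2d$. Suppose that $n$ particles lie within distance $4d$ of $x_j$. There are at most $\binom{n-1}3$ such sets $\alpha$, and each of these particles has $G_i\ge c\binom{n-1}3g(d)$. Thus $s_{jd}\le C$. It follows that
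\begin{equation}\label{gradient}
|\nabla_j\cG|^2\le C\Big(\sum_d\frac{s_{jd}}d\Big)^2\le C\sum_d\frac{s_{jd}}{d^2}\le C\Gamma_j\le Cb^{-2}.
\end{equation}
The Schwarz inequality also gives $|\nabla_j\nabla_k\cG|\le C(\Gamma_j+\Gamma_k)$.

The relative coordinates of four particles form a space of dimension $9$, and $13/2<9-2$. Hence $-\Delta g_\alpha\ge cg_\alpha/d_\alpha^2-Cg_\alpha/b_1^2$. By concavity of the logarithm,
\begin{equation}\label{superharmonic}
-\Delta\cG\ge c\Lambda-Cb_1^{-2}\sum_i\frac{G_i}{\sigma+G_i}.
\end{equation}
For $t>0$, expand $\E\sum_j|\xi_j-t\nabla_j\cG|^2\ge0$ and integrate by parts. This gives
\begin{equation}\label{flux}
\E\sum_jq_j\ge\E\big[-t\Delta\cG-2t\nabla\Omega\cdot\nabla\cG-t^2|\nabla\cG|^2\big].
\end{equation}

Consider the term $\nabla\Omega\cdot\nabla\cG$. Two particles $j,k$ that are each other's only neighbour within distance $1$ contribute $\nabla\omega(x_j-x_k)\cdot(\nabla_j-\nabla_k)\cG$. By symmetry, $(\nabla_j-\nabla_k)\cG$ vanishes at $x_j=x_k$. So this contribution is at most $C(\Gamma_j+\Gamma_k)$ in absolute value. By ($\Omega$2) and \eqref{gradient}, all other particles together contribute at most $C\cT_1$. Thus
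\[
|\nabla\Omega\cdot\nabla\cG|\le C\cT_1+C\sum_j\Gamma_j1(\nu_j\ge1).
\]
Let $1\le r\le b$. Fix all particles except $j$, and consider those $k$ that have no other fixed particle within distance $2r$. The balls of radius $r$ around them are disjoint, and on each ball $\Gamma_j$ is comparable to a constant. Apply \eqref{P3} on these balls. If $x_j$ is within distance $1$ of any other fixed particle, then $\nu_j(2r+1)\ge2$. Therefore
\[
\E\sum_j\Gamma_j1(\nu_j\ge1)\le C_r\cE+Cr^{-3}\E\Lambda .
\]
Choose $r$ large and $t$ small, depending only on $V$. Then \eqref{gradient}, \eqref{superharmonic} and \eqref{flux} give
\[
\E\Lambda\le C\cE+Cb_1^{-2}\,\E\sum_i\min\{1,G_i/\sigma\}.
\]

It remains to bound the last sum. We have $G_i\le\sum_dg(d)\nu_i(4d)^3$, where only terms with $\nu_i(4d)\ge3$ occur. Moreover,
\[
\min\{1,g\nu^3\}\le\min\{g^{2/3}\nu^2,\,g^{1/3}\nu\}\le C\big(g^{2/3}d^6+g^{1/3}d^3\big)\,h\big(\nu/(4d)^3\big).
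\]
Summing over $d$ and using \eqref{count}, we get $\E\sum_i\min\{1,G_i/\sigma\}\le C_{b,\sigma}\,b_1^{5/3}\cE$. Since $5/3<2$, the lemma follows.
\end{proof}

Let $K_0$ be an absolute constant with two properties: $G_i\le K_0G_j$ if $|x_i-x_j|\le10b$, and moving three particles by at most $10b$ changes each $G_i$ by at most the factor $K_0$. Choose an absolute constant $K\ge2K_0$ such that $G_i\le K^{-1}$ implies $\nu_i(10b)\le2$.

For $\sigma\le\gamma\le K^{-2}$, call particle $i$ \emph{high} if $G_i>K\gamma$, \emph{low} if $G_i<\gamma/K$, and \emph{intermediate} otherwise. A particle that is not high has at most two others within distance $10b$.

\begin{lem}\label{thinning}
With $C$ depending only on $V$,
\[
\E\sum_{i\ \rm high}(q_i+W_i)\ge-C\,\E\sum_{i\ \rm intermediate}(q_i+\tau_i+\Lambda_i).
\]
\end{lem}

\begin{proof}
Let $\theta_i\in[0,\pi/2]$ be a fixed smooth function of $G_i/\gamma$, equal to $0$ for $G_i\le\gamma$ and to $\pi/2$ for $G_i\ge2\gamma$. Given $X$, keep each particle independently with probability $\sin^2\theta_i$. Let $S$ be the set of kept particles and $P(S|X)$ its law. From now on $\E$ includes this randomness.

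Put $\zeta_j=\frac12\nabla_j\log P(S|X)$. Then $\E[\zeta_j|X]=0$. Since $|\nabla G_i|^2\le CG_i\sum_{\alpha\ni i}g_\alpha/d_\alpha^2$, we also have
\begin{equation}\label{fisher}
\E\Big[\sum_j|\zeta_j|^2\,\Big|\,X\Big]\le\sum_i|\nabla\theta_i|^2\le C\sum_{i\ \rm intermediate}\Lambda_i .
\end{equation}
A high particle is always kept, together with all particles within distance $1$ of it. A low particle is never kept. If a kept particle and a deleted particle are within distance $1$, then both are intermediate.

Define $p_S(X_S)=\int\Psi^2P(S|X)\,dX_{S^c}$. Apply $H_{|S|}\ge0$ to $\sqrt{p_S}$ and sum over $S$. By \eqref{gauge},
\begin{equation}\label{applied}
0\le\E\sum_{i\in S}\Big(\big|\tfrac12\nabla_i\log p_S-\nabla_i\Omega(X_S)\big|^2+W_i(X_S)\Big).
\end{equation}
For high $i$ we have $W_i(X_S)=W_i(X)$. For the other $i\in S$ we have $|W_i(X_S)|\le C\tau_i$.

Let $\E'$ denote the expectation given $S$ and $X_S$. Then
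\[
\tfrac12\nabla_i\log p_S-\nabla_i\Omega(X_S)=\E'\big[\xi_i+\zeta_i+\nabla_i\Omega(X)-\nabla_i\Omega(X_S)\big].
\]
The last difference vanishes for high $i$. Otherwise it equals $\sum_{j\notin S}\nabla\omega(x_i-x_j)+O(\tau_i)$, by ($\Omega$2) and ($\Omega$3).

This sum cannot be estimated by its absolute value, because that would produce a two-body error. Instead, put $\phi_{ij}=\frac12(1-f(x_i-x_j)^{-2})$ and integrate by parts in the deleted variable $x_j$:
\[
0=\E'\big[\nabla_j\phi_{ij}+2\phi_{ij}\big(\xi_j+\zeta_j+\nabla_j\Omega(X)\big)\big].
\]
On the support of $\phi_{ij}$ we have $\nabla_j\Omega(X)=-\nabla\omega(x_i-x_j)+O(\tau_j)$. Also,
\[
\nabla_j\phi_{ij}-2\phi_{ij}\nabla\omega(x_i-x_j)=-\nabla\omega(x_i-x_j).
\]
Hence $\E'\nabla\omega(x_i-x_j)=\E'\big[2\phi_{ij}(\xi_j+\zeta_j+O(\tau_j))\big]$.

We conclude that the vector in \eqref{applied} equals $\E'[\xi_i+\zeta_i+r_i]$, where $r_i=0$ for high $i$ and
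\[
\sum_{i\in S}|r_i|^2\le C\sum_{j\ \rm intermediate}(q_j+|\zeta_j|^2+\tau_j).
\]
Here we used that an intermediate particle has at most two neighbours. Now apply Jensen's inequality in \eqref{applied}. For high particles the cross term $\xi_i\cdot\zeta_i$ has zero expectation, since being high is a property of $X$. With \eqref{fisher}, this proves the lemma.
\end{proof}

For a triple with centre of mass $z$, let $\mathbb B\subset\R^6$ be the ball of relative coordinates on which $\sum|x_i-z|^2\le b^2$. Put $w_b=1_{\mathbb B}/|\mathbb B|$, the volume being taken with respect to $dy$. Let $G^*$ be the common value of $G_i$ for the three particles after all three have been moved to $z$. It depends only on $z$ and on the other particles.

\begin{lem}\label{dyson}
Let $\eta>0$. For every sufficiently large $b$ there are $\sigma$ and $b_1$ such that
\[
(1+\eta)\cE\ge(D-\eta)\,\E\sum_{\rm triples}w_b\,1(G^*\le\sigma).
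\]
\end{lem}

\begin{proof}
We begin with three particles. Let $\phi\in H^1(\mathbb B)$ have mean $\phi_{\mathbb B}$, and let $\mathfrak r$ be the radial variable. Choose a cutoff $\chi$ that equals $1$ for $\mathfrak r\le2$, vanishes at $\mathfrak r=b$, and satisfies $|\nabla\chi|\le C/(\mathfrak r\log b)$. Set $F=\phi_{\mathbb B}+\chi(\phi-\phi_{\mathbb B})$. By \eqref{E3}, $\cE_3(F)\ge D\phi_{\mathbb B}^2$.

The $W_i$ are supported in $\mathfrak r\le2$, and the Hardy--Poincar\'e inequality gives $\int_{\mathbb B}\mathfrak r^{-2}|\phi-\phi_{\mathbb B}|^2\le C\int_{\mathbb B}|\nabla\phi|^2$. The weight $e^{2\Omega}$ is bounded above and below, and equals $1$ outside a fraction $O(b^{-3})$ of $\mathbb B$. Using Poincar\'e's inequality once more, we obtain, as $b\to\infty$,
\begin{equation}\label{ball}
\int_{\mathbb B}\Big((1+o(1))|\nabla\phi|^2+\sum_iW_i\phi^2\Big)e^{2\Omega}dy\ge(D-o(1))\int w_b\,\phi^2e^{2\Omega}dy .
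\end{equation}

Return to $N$ particles. Call a triple free if $G^*\le\gamma$ and its relative coordinates lie in $\mathbb B$. The members of a free triple are not high. So no other particle is within distance $10b$ of them, and distinct free triples are disjoint. Every low particle with $\tau_i>0$ belongs to a free triple. Therefore
\[
\sum_{i\ \rm not\ high}(q_i+W_i)\ge\sum_{\rm free\ triples}\ \sum_{i\ \rm in\ the\ triple}(q_i+W_i)-C\sum_{i\ \rm intermediate}\tau_i .
\]
For each triple, fix $z$ and the other particles, and apply \eqref{ball} if $G^*\le\gamma$. Adding Lemma \ref{thinning} gives
\[
(1+o(1))\cE\ge(D-o(1))\,\E\sum_{\rm triples}w_b1(G^*\le\sigma)-C\,\E\sum_{i\ \rm intermediate}(q_i+\tau_i+\Lambda_i).
\]
Take $\sigma=K^{-3J}$ and average over $\gamma=K^{-3},K^{-6},\dots,K^{-3J}$. A particle is intermediate for at most one of these values. By \eqref{gauge} and Lemma \ref{hardy}, the average of the last term is at most $C\cE/J$ once $b_1$ is large. Choose $J$ large.
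\end{proof}

\begin{lem}\label{boxes}
Let $\eta'>0$ and $A\ge0$. There is $\bar n$ such that, for all sufficiently small $\bar\rho$, all $0\le\lambda\le\bar\rho$, and $\ell=(\bar n/\bar\rho)^{1/3}$,
\[
H_N(V_\lambda)\ge\sum_i\overline{\min\{\varepsilon(\varrho_i),A\bar\rho^2\}}-\eta'\bar\rho^2N .
\]
\end{lem}

\begin{proof}
We choose, in this order, a small $\eta$, the number $\bar n=1/\eta$, large integers $k$ and $n_*$, and then $b,\sigma,b_1$ as in Lemma \ref{dyson}. Finally we let $\bar\rho\to0$. Fix a grid of side $\ell$, and let $n_B$ be the number of particles in the cube $B$. We write $\sum_\le$ and $\sum_>$ for sums over cubes with $n_B\le n_*$ and $n_B>n_*$. In each cube we condition on the set of particles it contains.

\emph{Triples.} Consider three particles in a cube with $n_B\le n_*$, and fix all the others. Let $\phi$ be the resulting function $\Phi$ on $B^3$, with mean $\phi_0$. Let $v$ be $e^{2\Omega}$ divided by its value with the triple removed. By ($\Omega$1), $v$ is bounded above and below, and equals $1$ outside a fraction $o(1)$ of $B^3$. Poincar\'e's inequality gives
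\[
\int\phi^2v\le(1+2\eta)\ell^9\phi_0^2+C_\eta\ell^2\int|\nabla\phi|^2 .
\]
We also have $\int w_b|\phi-\phi_0|^2\le Cb^{-4}\int|\nabla\phi|^2$. To see this, first subtract the mean in the second variable and use \eqref{P1}. The remainder does not depend on that variable, and contributes at most $Cb^{-3}\ell^{-1}\int|\nabla\phi|^2$.

Next, with $C'$ depending on $b,\sigma,b_1$, we have $G^*\le C'\big(\sum_l(1+|x_l-z|)^{-8}\big)^3$, where $l$ runs over the other particles. It follows that
\[
\int_{B^3}w_b1(G^*\le\sigma)\,v\ge(1-\eta)\ell^3-C'\sum_l\int_B(1+|x_l-z|)^{-8}dz .
\]
Combine these three estimates, and sum over triples and cubes. The gradient terms total at most $C_\eta n_*^2b^{-4}\cE\le\eta\cE$. The last term contributes at most $C'n_*^3\ell^{-9}N$. By Lemma \ref{dyson},
\begin{equation}\label{triples}
(1+C\eta)\cE\ge(D-C\eta)\ell^{-6}\,\E\sum\nolimits_\le\binom{n_B}3-o(1)\ell^{-6}N .
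\end{equation}

\emph{Pairs.} Subdivide the grid into cubes of side $s=\ell/k$. Let $\mathcal U_s$ be the sum of $U(x_i-x_j)$ over pairs in the same small cube. Since $U\ge0$,
\begin{equation}\label{sliding}
\sum_{i<j}U(x_i-x_j)\le(1+C/s)\,\overline{\mathcal U_s}.
\end{equation}

Suppose first that $n_B\le n_*$. The pairs $i,j$ for which a third particle is within distance $2$ of $x_i$ contribute at most $C\cT_2$ in total. For any other pair, fix all particles except $j$. On the support of $U(x_i-x_j)$ the weight of $x_j$ is $f(x_i-x_j)^2$, and on all but a fraction $o(1)$ of $B$ it is $1$. By \eqref{P1}, the pair contributes at most $(1+2\eta)\kappa\ell^{-3}+C_\eta\E q_j$.

Now suppose that $n_B>n_*$. By \eqref{cube}, the small cubes containing at least three particles contribute at most $Cs^3\cE$ in total. Since $\lambda s^3\le1/(\eta k^3)$, we can choose $k$ with $C\lambda s^3\le\eta/2$. By \eqref{P3}, a small cube containing two particles $i,j$ contributes at most $C\E q_j+Cs^{-3}$. Altogether, for small $\bar\rho$,
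\begin{equation}\label{pairs}
\lambda\E\,\mathcal U_s\le\eta\cE+(1+2\eta)\frac{\lambda\kappa}{2\ell^3}\,\E\sum\nolimits_\le n_B^2+C_\eta\bar\rho^2\,\E\sum\nolimits_>n_B ,
\end{equation}
where $C_\eta$ does not depend on $n_*$.

\emph{Crowded cubes.} By \eqref{cube},
\begin{equation}\label{crowded}
\eta\cE\ge c\eta^3n_*^2\bar\rho^2\,\E\sum\nolimits_>n_B .
\end{equation}
Choose $n_*$ so that $c\eta^3n_*^2\ge2C_\eta+A$.

Combine \eqref{triples}--\eqref{crowded} and average over the grid. Use \eqref{kappa}, the inequality $\binom n3\ge(1-\eta)n^3/6-Cn/\eta$, and $\ell^{-6}=\eta^2\bar\rho^2$. Up to an error $C\eta\bar\rho^2$ per particle, a particle in a cube with $n_B>n_*$ receives at least $A\bar\rho^2$. Any other particle receives at least $\varepsilon(\varrho_i)-C\eta\varrho_i^2$. This is at least $\varepsilon(\varrho_i)-C\eta^{1/2}\bar\rho^2$ if $\varrho_i\le\eta^{-1/4}\bar\rho$. It is at least $A\bar\rho^2$ otherwise, provided $\eta$ is small. This proves the lemma.
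\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We have already shown that $0<D<\infty$. By \eqref{kappa}, $|a|$ and $\rho_0$ are comparable to $\lambda$.

(i) Put $\rho_1=\max\{\rho,\rho_0\}$. For the upper bound, confine the particles to a subcube in which their density is $\rho_1$. Apply Lemma \ref{upper} with $D'$ close to $D$ and $u$ close to the constant $1$.

For the lower bound, put $p=\rho_1^2\varepsilon'(\rho_1)\ge0$ and $\mu=\varepsilon(\rho_1)+p/\rho_1$. Since $\rho_1\geq\rho_0$, the line $\mu\varrho-p$ supports the convex envelope of $\varrho\,\varepsilon(\varrho)$ on $[0,\infty)$ at $\rho_1$. Hence $\varepsilon(\varrho)\ge\mu-p/\varrho$ for all $\varrho>0$.

Take $\bar\rho=\rho+\lambda$ in Lemma \ref{boxes}, and choose a constant $A$ with $\mu\le A\bar\rho^2$. The sum $\sum_i1/\varrho_i$ is the volume of the occupied cubes, which is at most $(L+2\ell)^3$. Therefore
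\[
e(\rho,V_\lambda)\ge\mu-p/\rho-\eta'\bar\rho^2=\varepsilon(\rho_1)-\eta'\bar\rho^2 ,
\]
where we used that $p=0$ if $\rho<\rho_1$.

(ii) We have $\varepsilon(\varrho)+\mu_0=\mu_0(\varrho/\rho_0-1)^2$. So \eqref{saturation} is Lemma \ref{boxes} with $\bar\rho=\lambda$ and $A=0$. It gives the lower bound on $\inf_NE_N(V_\lambda)/N$. The upper bound follows from (i) with $\rho=\rho_0$.

(iii) Fix $u$ and $D'$ in Lemma \ref{upper}, and take $\rho=c_0\lambda$ with $c_0$ small. The energy per particle is then at most $-c\lambda^2+C(\lambda/N)^{2/3}$. This is negative for $N\ge C\lambda^{-2}$.

Conversely, use \eqref{sliding} for a grid with $s^3=c_1/\lambda$, where $c_1$ is a small constant. By \eqref{cube} and \eqref{P3}, for small $\lambda$,
\[
\lambda\,\E\sum_{i<j}U(x_i-x_j)\le\frac12\cE+C\lambda^2\,\E\sum_j1(\nu_j(2s)\ge1).
\]
With the other particles fixed, the set of $x_j$ for which $\nu_j(2s)\ge1$ has volume at most $CNs^3$. By the Sobolev inequality on $\R^3$ and ($\Omega$1), its probability is at most $C(Ns^3)^{2/3}\E q_j$. Thus the last term is at most $C(N\lambda^2)^{2/3}\cE$. We conclude that $H_N(V_\lambda)\ge0$ for $N\le c\lambda^{-2}$.
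\end{proof}

\end{document}
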